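\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\rk}{rk}
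\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\title[On linear representations of random groups]{On linear representations of \\ random groups with few relators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20P05; Secondary 20F05, 20G15}

\begin{document}

\begin{abstract}
It is shown that a group with $k\geq 2$ generators and at least $k$ long random relators has, with probability tending to one, only finite linear images of any fixed degree, over all fields at once. The number of relators is optimal. For any fixed number of relators, we also determine the dimension of those components of a representation variety which contain a Zariski dense representation into a semisimple group. Over $\bbC$, this dimension formula had been announced under the Generalised Riemann Hypothesis. The proofs given here are unconditional.
\end{abstract}

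\maketitle

\section{Introduction}

\subsection{State of the art}
Let $F$ be the free group on $x_1,\dots,x_k$, where $k\geq 2$. Choose $w_1,\dots,w_r$ independently and uniformly among the cyclically reduced words of length $\ell$, and put
\[
\Gamma=\langle x_1,\dots,x_k\mid w_1,\dots,w_r\rangle .
\]
This is the \emph{few-relator model} of a random group: $k$ and $r$ are fixed and $\ell$ tends to infinity. An event holds \emph{with high probability} if its probability tends to $1$. It holds \emph{with overwhelming probability} if it fails with probability at most $e^{-c\ell}$, for some $c>0$ and all large $\ell$.

With high probability $\Gamma$ is an infinite hyperbolic group with a $C'(1/6)$ presentation (see \cite{Ol05}). It is therefore linear over $\bbZ$, by \cite{Wi04,HW08,Ag13}. The degree of the resulting representation depends on the relators, and one would like to know which representations exist in a fixed degree.

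If $r<k$, then $\Gamma$ maps onto $\bbZ$. For $r\geq k$ one may count parameters. Up to conjugacy, the Zariski dense representations of $F$ in a semisimple group of dimension $g$ depend on $(k-1)g$ parameters, and each relator ought to impose $g$ conditions. This predicts a positive answer to the following question.

\begin{problem*}
Let $r\geq k$ and $d\geq 1$. Is it true with high probability that every representation of $\Gamma$ of degree $d$, over any field, has finite image?
\end{problem*}

Two earlier results come closest. Kozma and Lubotzky \cite{KL19} proved that, for a random group of positive density, all representations of a fixed degree over all fields have image of order at most $2$. Their argument needs the number of relators to grow with $\ell$.

For a fixed number of relators, Becker, Breuillard and Varj\'u \cite{BBV} have announced a description of the Zariski dense representations in a complex semisimple group, covering both the dimension and the number of components. It confirms the parameter count, but it is conditional on the Generalised Riemann Hypothesis (GRH). We rely on the announcement for this account, and we are not aware of an unconditional proof.

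\subsection{Main results}
Our first result solves the problem.

\begin{thmABC}\label{thm:A}
Let $r\geq k\geq 2$ and $d\geq 1$. With high probability, for every field $K$ every homomorphism $\Gamma\to\GL_d(K)$ has finite image.
\end{thmABC}

Together with the linearity of $\Gamma$, this gives at once the following.

\begin{corABC}\label{cor:B}
For $r\geq k$, the least degree of a faithful representation of $\Gamma$ tends to infinity in probability. In particular, for every $d$ there is an infinite hyperbolic group with two generators and two relators which is linear over $\bbZ$, but has no infinite linear image of degree $d$.
\end{corABC}

Behind Theorem~\ref{thm:A} lies a dimension formula which holds for every $r$.

\begin{thmABC}\label{thm:C}
Let $G$ be a linear algebraic group over an algebraically closed field, and suppose that $G^\circ$ is semisimple of dimension $g>0$. With overwhelming probability, every irreducible component of $\Hom(\Gamma,G)$ which contains a Zariski dense representation has dimension $(k-r)g$. Moreover, the Zariski dense representations form finitely many conjugacy classes if $r=k-1$, and there are none if $r\geq k$.
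\end{thmABC}

This removes GRH from the dimension statement of \cite{BBV}, and extends it to disconnected groups and to all characteristics. We do not recover the irreducibility statements of \cite{BBV}; see Problem~\ref{prob:irr}.

One step of our proof uses the dichotomy on which Kionke, Otmen, Toti, Vannacci and Weigel \cite{KOTVW} base their work on probabilistic identities: the zero set of an analytic map is negligible, unless the map vanishes on an open set. For linear groups, the corresponding statement on word maps goes back to Larsen and Shalev \cite{LS16}. In those papers the word is fixed and the representation is random. Here the word is random and the representation is the unknown.

For the Haar measure the dichotomy applies as it stands, and it controls the subgroups of bounded index in $\Gamma$. For the law of $\rho(w)$, with $\rho$ fixed and $w$ random, we need a quantitative estimate of the kind proved by Becker and Breuillard \cite{BB25}. That estimate only shows that a relator lowers the dimension by one.

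The new step, Proposition~\ref{pr:avoid}, concerns the law of a \emph{solution} $\rho$ of the random equation $\rho(w)=1$ on a variety $V$. By induction on $\dim V$, the solutions do not concentrate on a hypersurface. Hence a function which vanishes at enough of them vanishes on $V$. An interpolation argument, in the spirit of the polynomial method of \cite{Dv09,GK10}, then shows that a relator lowers the dimension by $g$.

Theorem~\ref{thm:C} is proved in Sections~\ref{sec:negligible} and~\ref{sec:dimension}. In Section~\ref{sec:primes} we treat all characteristics simultaneously. In Section~\ref{sec:solvable} we exclude infinite virtually solvable images and prove Theorem~\ref{thm:A}. From \cite{KL19} we borrow the scheme of adding one relator at a time under B\'ezout's inequality, and the use of the effective Nullstellensatz to limit the characteristics.

\subsection*{Notational conventions}
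We write $\lambda_\ell$ for the uniform measure on the cyclically reduced words of length $\ell$. We write $\mu_\ell$ for the law of a product of $\ell$ independent uniform elements of $\{x_1^{\pm1},\dots,x_k^{\pm1}\}$. The letters $c$ and $C$ denote positive constants which do not depend on $\ell$ and may change from line to line.

\section{Preliminaries}

\subsection{Random words and Haar measure}
The following lemma lets us replace $\lambda_\ell$ by measures which are easier to handle.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}[(i)]
\item For every $\ell\geq 2$ there is $\ell'\in[\ell,8\ell]$ such that $\lambda_\ell\leq 32\ell\,\mu_{\ell'}$.
\item If $X$ is a closed subset of $\widehat F^{\,r}$ of Haar measure zero, then $\lambda_\ell^r(X)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
At least half of the reduced words of length $\ell$ are cyclically reduced.

(i) The length of the simple random walk changes by $\pm1$ at each step, and increases with probability at least $3/4$. By Chebyshev's inequality it reaches $\ell$ within $8\ell$ steps with probability at least $1/2$. So some $\mu_{\ell'}$ gives mass at least $1/(16\ell)$ to the sphere of radius $\ell$, and $\mu_{\ell'}$ is constant on this sphere.

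(ii) Let $Q$ be a finite quotient of $F$ and let $A$ be the adjacency operator of its Cayley graph. The sum of the reduced words of length $\ell$ acts as $P_\ell(A)$, where $P_{\ell+1}(T)=TP_\ell(T)-(2k-1)P_{\ell-1}(T)$ for $\ell\geq2$. Hence $P_\ell(\tau)=o((2k-1)^\ell)$ for $-2k<\tau<2k$. The eigenvalues $\pm2k$ of $A$ have multiplicity at most one, with eigenfunctions of constant modulus. It follows that every element of $Q$ has $\lambda_\ell$-probability at most $4/|Q|+o(1)$. Since $X$ is closed and null, its image in $Q^r$ has arbitrarily small density for suitable $Q$.
\end{proof}

We record the dichotomy of \cite{KOTVW} in the case that we need.

\begin{lemma}[{\cite[Lemmas 3.2 and 3.3]{KOTVW}}]\label{lem:dichotomy}
A fibre of an analytic map $\bbZ_p^N\to\bbQ_p^{N'}$ has Haar measure zero or has an interior point. In particular, the zero set of a non-zero polynomial map has measure zero.
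\end{lemma}

\subsection{Degrees}
Let $K$ be algebraically closed. The \emph{degree} of a closed subset of $K^N$ is the sum of the degrees of its irreducible components. It is multiplicative on products and does not increase under linear projections. It satisfies B\'ezout's inequality $\deg(X\cap Y)\leq\deg X\cdot\deg Y$; see \cite{He83}.

Let $K[X]_{\leq t}$ be the space of functions on $X$ given by polynomials of degree at most $t$. If $X$ is irreducible of dimension $m$, then
\begin{equation}\label{eq:hilbert}
t^m/m!\leq\dim K[X]_{\leq t}\leq\deg X\cdot(t+1)^m .
\end{equation}
The lower bound holds because some $m$ coordinates are algebraically independent on $X$. The upper bound is due to Chardin \cite{Ch89}.

\subsection{Dense representations}\label{subsec:dense}
Until the end of Section~\ref{sec:dimension}, $G$ is a closed subgroup of $\SL_n(K)$ such that $G^\circ$ is semisimple of dimension $g>0$. We identify $\Hom(F,G)$ with $G^k$. The entries of $\rho(w)$ are polynomials in $\rho$ of degree at most $n|w|$. We call $\rho$ \emph{dense} if $\rho(F)$ is Zariski dense in $G$.

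Fix $t$ and a basis $(f_i)$ of $K[G]_{\leq t}$. No non-zero element of $K[G]_{\leq t}$ vanishes on $\rho(F)$ if, and only if, the matrix $(f_i(\rho(w)))_{i,w}$ has full rank. This is an open condition on $\rho$. Consequently, an irreducible closed set $V\subseteq G^k$ has a dense point over some extension of $K$ if, and only if, its generic point is dense. We then call $V$ \emph{essential}.

For a closed set $X\subseteq G^k$, let $\edim X$ be the largest dimension of an essential component of $X$, with $\edim X=-\infty$ if there is none. This number is monotone in $X$ and does not change when $K$ is enlarged.

\begin{lemma}\label{lem:orbit}
Let $X\subseteq G^k$ be closed and stable under conjugation by $G^\circ$, and let $V$ be an essential component of $X$. Then $\dim V\geq g$. If equality holds, then all dense points of $V$ are conjugate. If $G$ and $X$ are defined over $\overline{\bbF}_p$, then $\dim V>g$.
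\end{lemma}
\begin{proof}
Enlarge $K$ so that $V$ has a dense point. The stabiliser in $G^\circ$ of a dense point is central, hence finite. So its orbit is a subset of $V$ of dimension $g$. If $\dim V=g$, then every such orbit is open in $V$, and any two of them meet. In the last case an open orbit would contain a point over $\overline{\bbF}_p$. This is impossible, because such a point has finite image.
\end{proof}

Our main external tool is Breuillard's uniform Tits alternative, which rests on the height gap theorem of \cite{Br11}.

\begin{thm}[{\cite[Theorem 1.1]{Br08}}]\label{thm:tits}
For every $d$ there is $N(d)$ with the following property. If $K$ is any field and $\rho\colon F\to\GL_d(K)$ has an image which is not virtually solvable, then there are $u,v\in F$ of length at most $N(d)$ such that $\rho(u)$ and $\rho(v)$ freely generate a free group of rank two.
\end{thm}

We also use Jordan's theorem: in characteristic zero, a finite linear group of degree $d$ has an abelian normal subgroup of index at most $J(d)$.

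\section{Subvarieties are negligible}\label{sec:negligible}

In this section and the next, the constants $c$ and $\ell_0$ in the propositions depend only on $k$, $n$ and an upper bound for $\deg G$. In particular, they do not depend on $K$ or on $\rho$. Estimates like the next two are due to Becker and Breuillard \cite{BB25}. We give proofs, since we need them for disconnected groups and uniformly in the characteristic.

\begin{proposition}\label{pr:subgroup}
There is $c>0$ such that $\mu_\ell\{w:\rho(w)\in H\}\leq e^{-c\ell}$ for all $\ell$, all dense $\rho$ and all closed subgroups $H\leq G$ with $\dim H<g$.
\end{proposition}
\begin{proof}
Let $F$ act on $Y=G/H$ through $\rho$, and let $P$ be the averaging operator of $\mu_1$ on $\ell^2(Y)$. It suffices to bound $\|P\|$ away from $1$.

Suppose that $\|P\|>1-\delta$. Then $\langle Pf,f\rangle>1-\delta$ for some finitely supported unit vector $f\geq0$. The probability measure $\nu=f^2$ satisfies $\|s\nu-\nu\|_1\leq\epsilon:=4\sqrt{k\delta}$ for every $s=x_i^{\pm1}$. We bound $\epsilon$ from below.

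For $y\in Y^m$, let $L(y)$ be the identity component of the stabiliser of $y$ in $G$. The mean of $\dim L(y)$ with respect to $\nu^m$ lies in $[0,n^2]$ and does not increase with $m$. So there is a power of two $m\leq2^{10n^2}$ such that this mean drops by at most $1/10$ from $m$ to $2m$. For independent $y,y'$ of law $\nu^m$, we get $L(y)=L(y,y')=L(y')$ with probability at least $4/5$. Hence there is a subgroup $L$ such that $T=\{y\in Y^m:L(y)=L\}$ has measure at least $4/5$.

We may assume that $m\epsilon<1/2$. Since $\|s\nu^m-\nu^m\|_1\leq m\epsilon$, the set $sT$ meets $T$, and so $\rho(s)$ normalises $L$. By density, $L$ is normal in $G$. Thus $G/L$ acts on $T$, with finite stabilisers.

As $\dim L<g$, the identity component of $G/L$ is semisimple and non-trivial. We apply Theorem~\ref{thm:tits} to the adjoint representation of $G/L$, whose degree is at most $n^2$. It gives $u,v\in F$, of length at most some $N=N(n)$, which generate a free group of rank two in $G/L$. This group is torsion-free, so it acts freely on $T$.

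Identify each of its orbits with the free group, and let $T_1\subseteq T$ consist of the reduced words beginning with $u^{\pm1}$. Put $T_2=T\smallsetminus T_1$. The sets $v^{-1}T_1,T_1,vT_1$ are disjoint, and so are $u^{-1}T_2,T_2,uT_2$. One of $T_1,T_2$ has at least half of the measure of $T$. Therefore
\[
\nu^m(T)\geq\tfrac32\nu^m(T)-2Nm\epsilon,
\]
which gives $\epsilon\geq1/(5Nm)$.
\end{proof}

\begin{proposition}\label{pr:subvariety}
There are $c>0$ and $\ell_0$ such that, for all $\ell\geq\ell_0$, all dense $\rho$ and all closed $X\subseteq G$ with $\dim X<g$ and $\deg X\leq e^{c\ell}$, one has
\[
\mu_\ell\{w:\rho(w)\in X\}\leq e^{-c\ell}.
\]
\end{proposition}
\begin{proof}
We use induction on $m=\dim X$, starting from the empty set. Let $c'$ be a constant which works in dimension less than $m$ and in Proposition~\ref{pr:subgroup}. Suppose first that $X$ is irreducible, of degree at most $e^{c'\ell/4}$. The group $H=\{h\in G:hX=X\}$ has dimension at most $m<g$.

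Let $u,u'$ have law $\mu_{\lfloor\ell/2\rfloor}$ and let $v$ have law $\mu_{\lceil\ell/2\rceil}$, all independent. By the Cauchy--Schwarz inequality,
\[
\bbP\bigl(\rho(uv)\in X\bigr)^2\leq\bbP\bigl(\rho(v)\in\rho(u)^{-1}X\cap\rho(u')^{-1}X\bigr).
\]
The two translates coincide only if $\rho(u'u^{-1})\in H$. Otherwise their intersection has dimension less than $m$ and degree at most $e^{c'\ell/2}$. So the right-hand side is at most $e^{-c'(\ell-1)}+e^{-c'\ell/2}$, and $\bbP(\rho(uv)\in X)\leq e^{-c'\ell/5}$ for large $\ell$. Summing over the irreducible components, we see that $c=c'/10$ works in dimension $m$.
\end{proof}

\section{The dimension of the representation variety}\label{sec:dimension}

We now show that a random equation has no dense solution on a variety of dimension less than $g$. The right-hand side $a$ is included for the sake of the induction.

\begin{proposition}\label{pr:avoid}
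There are $c>0$ and $\ell_0$ with the following property. Let $\ell\geq\ell_0$, let $V\subseteq G^k$ be closed with $\dim V<g$ and $\deg V\leq e^{c\ell}$, and let $a\in F$ with $|a|\leq e^{c\ell}$. Then
\[
\mu_\ell\{w:\rho(w)=\rho(a)\text{ for some dense }\rho\in V\}\leq e^{-c\ell}.
\]
\end{proposition}
\begin{proof}
We use induction on $m=\dim V$, starting from the empty set. Let $c'$ work in dimension less than $m$ and in Proposition~\ref{pr:subvariety}. Put
\[
\gamma=\frac{c'}{4g+9},\qquad\Delta=\lfloor e^{\gamma\ell}\rfloor,\qquad t=\Delta^{2m+4},\qquad t'=2n\Delta t .
\]
For large $\ell$ we have $\ell\leq\Delta$ and
\begin{equation}\label{eq:small}
\max\{\Delta t',\ t\deg G,\ 4\Delta\deg G\}<e^{c'\lfloor\ell/2\rfloor}.
\end{equation}
It suffices to prove that the probability is at most $1/\Delta$ when $V$ is irreducible of dimension $m$ and $\deg V,|a|\leq\Delta$. Indeed, we may then sum over the components and take $c=\gamma/3$.

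Suppose that the probability exceeds $1/\Delta$. Then $V$ is essential. Write $w=uv$, where $u$ and $v$ are independent of laws $\mu_{\lfloor\ell/2\rfloor}$ and $\mu_{\lceil\ell/2\rceil}$. We say that $u$ \emph{meets $v$ at $\rho$} if $\rho\in V$ is dense and $\rho(u)=\rho(av^{-1})$. We call $u$ \emph{heavy} if it meets a random $v$ with probability at least $1/(2\Delta)$. A random $u$ is heavy with probability at least $1/(2\Delta)$.

For each $b\in F$, the map $\rho\mapsto\rho(b)$ sends $V$ into a single component of $G$, which we denote by $G_b$. Since $G$ has at most $\deg G$ components, one of them, say $G_*$, satisfies
\begin{equation}\label{eq:heavy}
\bbP(u\text{ is heavy and }G_u=G_*)\geq\frac1{2\Delta\deg G}.
\end{equation}
Put $h=\dim K[V]_{\leq t'}$ and $N=8\Delta h$. Let $v_1,\dots,v_N$ be independent copies of $v$.

\medskip
\emph{Step 1:} Interpolation.\\
Let $f\in K[V\times G_*]_{\leq t}$. If $|b|\leq2\Delta$ and $G_b=G_*$, then $f_b(\rho)=f(\rho,\rho(b))$ defines an element $f_b\in K[V]_{\leq t'}$. So the condition $f_b=0$ amounts to at most $h$ linear equations on $f$. By \eqref{eq:hilbert} and because $m<g$, for large $\ell$ we have
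\[
Nh=8\Delta h^2\leq C\Delta^{2m+3}t^{2m}=\frac{Ct^{2m+1}}{\Delta}<\frac{t^{m+g}}{(m+g)!}\leq\dim K[V\times G_*]_{\leq t}.
\]
Hence there is $f\neq0$, depending only on $v_1,\dots,v_N$, such that $f_b=0$ for all $b\in\{av_1^{-1},\dots,av_N^{-1}\}$ with $G_b=G_*$.

\medskip
\emph{Step 2:} A function which vanishes at the meeting points vanishes on $V$.\\
Fix a heavy $u$. Let $I_j\leq K[V]_{\leq t'}$ be the space of functions which vanish at all points where $u$ meets one of $v_1,\dots,v_j$. We claim that $I_N=0$ with probability at least $1/2$.

Condition on $v_1,\dots,v_j$, and suppose that $I_j$ contains some $q\neq0$. The zero set $Y$ of $q$ in $V$ has dimension less than $m$ and degree at most $\Delta t'$. We apply the induction hypothesis to $Y$ and $u^{-1}a$. By \eqref{eq:small}, the probability that $u$ meets $v_{j+1}$ at a point of $Y$ is at most $1/(4\Delta)$. So, with probability at least $1/(4\Delta)$, they meet at a point outside $Y$, and then $I_{j+1}\neq I_j$. Consequently
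\[
h\geq\sum_{j=0}^{N-1}\bbP(I_{j+1}\neq I_j)\geq\frac{N}{4\Delta}\,\bbP(I_N\neq0)=2h\,\bbP(I_N\neq0),
\]
which proves the claim.

\medskip
\emph{Step 3:} Conclusion.\\
Suppose that $G_u=G_*$ and that $u$ meets $v_j$ at $\rho$. Then $b=av_j^{-1}$ satisfies $G_b=G_*$, and $f_u(\rho)=f_b(\rho)=0$. Thus $f_u\in I_N$. By \eqref{eq:heavy}, Step 2 and Fubini's theorem, we can fix $v_1,\dots,v_N$, and with them $f$, in such a way that
\[
\bbP(G_u=G_*\text{ and }f_u=0)\geq\frac1{4\Delta\deg G}.
\]
Let $\eta$ be the generic point of $V$, viewed as a dense representation over an algebraic closure of $K(V)$. The function $f(\eta,\cdot)$ is non-zero on $G_*$. So its zero set $X$ has dimension less than $g$ and degree at most $t\deg G$. The event above implies that $\eta(u)\in X$. By Proposition~\ref{pr:subvariety}, it has probability at most $e^{-c'\lfloor\ell/2\rfloor}$. This contradicts \eqref{eq:small}.
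\end{proof}

For $V\subseteq G^k$ and $w\in F$, we write $V(w)=\{\rho\in V:\rho(w)=1\}$.

\begin{proposition}\label{pr:cut}
There are $c>0$ and $\ell_0$ such that, for all $\ell\geq\ell_0$ and all closed $V\subseteq G^k$ with $\deg V\leq e^{c\ell}$, one has
\[
\lambda_\ell\{w:\edim V(w)>\edim V-g\}\leq e^{-c\ell}.
\]
\end{proposition}
\begin{proof}
We may discard the inessential components of $V$ and assume that $m=\dim V=\edim V\geq0$. Put $j=\max\{m-g+1,0\}$. Let $\Lambda$ be the intersection of $j$ affine hyperplanes whose coefficients are algebraically independent over $K$. We work over an algebraically closed field of infinite transcendence degree over the field generated by $K$ and these coefficients. The set $V\cap\Lambda$ has dimension less than $g$ and degree at most $\deg V$.

Suppose that $V(w)$ has an essential component $W$ with $\dim W>m-g$, so that $\dim W\geq j$. Consider the pairs which consist of a point of $W$ and $j$ affine forms vanishing at it. They form an irreducible variety, which dominates both $W$ and the space of $j$-tuples of affine forms. Hence $W\cap\Lambda$ contains a point $\rho$ which is generic in $W$ over $K$. This point is dense, lies in $V\cap\Lambda$ and satisfies $\rho(w)=1$. The result follows from Proposition~\ref{pr:avoid} with $a=1$ and Lemma~\ref{lem:transfer}(i), after decreasing $c$.
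\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Embed $G$ in some $\SL_n$. Put $V_0=G^k$ and $V_j=V_{j-1}(w_j)$, so that $V_r=\Hom(\Gamma,G)$. By B\'ezout's inequality,
\begin{equation}\label{eq:degV}
\deg V_j\leq(\deg G)^k(n\ell)^{jn^2}.
\end{equation}
The relator $w_j$ is independent of $V_{j-1}$. So Proposition~\ref{pr:cut} shows that, with overwhelming probability, $\edim V_j\leq\edim V_{j-1}-g$ for all $j$. Then $\edim V_r\leq(k-r)g$.

On the other hand, $V_r$ is a fibre of a morphism $G^k\to G^r$ of smooth varieties. So all its components have dimension at least $(k-r)g$. The remaining assertions follow from Lemma~\ref{lem:orbit}.
\end{proof}

\begin{remark}
If $r\leq k-2$ and $G$ is a connected complex semisimple group, then dense representations exist with high probability. Indeed, by Lemmas~\ref{lem:transfer}(ii) and~\ref{lem:dichotomy}, the matrix of exponent sums of the relators has rank $r$ with high probability. For large $p$, the pro-$p$ completion of $\Gamma$ is then free of rank $k-r\geq2$. A semisimple Lie algebra of characteristic zero is generated by two elements. So this completion maps onto an open subgroup of the group of $\bbQ_p$-points of the split form of $G$, and it remains to embed $\bbQ_p$ in $\bbC$.
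\end{remark}

\section{All characteristics at once}\label{sec:primes}

The estimate of Proposition~\ref{pr:cut} is uniform in the characteristic, but it cannot be summed over all primes. We show that only polynomially many primes need attention at each step.

\begin{lemma}\label{lem:primes}
Given $N$ and $s$, there is $C$ with the following property. Let $L\geq3$, and let $f_1,\dots,f_s\in\bbZ[T_1,\dots,T_N]$ have degree at most $L$ and coefficients of absolute value at most $e^L$. Let $W_0$ and $W_p$ be their common zero sets over $\overline{\bbQ}$ and $\overline{\bbF}_p$. Then $\dim W_p\leq\dim W_0$ for all but at most $L^C$ primes $p$.
\end{lemma}
\begin{proof}
Let $m=\dim W_0$, with $m=-1$ if $W_0$ is empty. We may assume that $m<N$. Let $I$ be a set of $m+1$ variables. Since $\deg W_0\leq L^s$, some non-zero polynomial $P$ in the variables $I$, of degree at most $L^s$, vanishes on $W_0$. By the effective Nullstellensatz \cite[Corollary 1.7]{Ko88}, a power of $P$ equals $\sum q_if_i$ with $\deg q_i\leq D:=(1+L^s)L^N$.

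Let $\alpha$ be the integer matrix of the map $(q_i)\mapsto\sum q_if_i$ on polynomials of degree at most $D$. Obtain $\beta$ from $\alpha$ by deleting the rows which correspond to monomials in the variables $I$, including the constant monomial. We have just seen that $\rk\alpha>\rk\beta$.

A non-zero minor of $\alpha$ of size $\rk\alpha$ has absolute value at most $\exp(L^C)$. So it has at most $2L^C$ prime divisors. Modulo any other prime $p$ the inequality $\rk\alpha>\rk\beta$ persists, and a non-zero polynomial in the variables $I$ vanishes on $W_p$. If this holds for every $I$, then $\dim W_p\leq m$.
\end{proof}

Let $\mathcal L_d$ be the finite set of group schemes $\mathbf G=\mathbf S\rtimes A$ over $\bbZ$ of the following form. The group $\mathbf S$ is a non-trivial adjoint semisimple Chevalley group of dimension at most $d^2$. The group $A$ consists of diagram automorphisms and is transitive on the simple factors.

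For each $\mathbf G\in\mathcal L_d$ we fix a closed embedding in some $\SL_n$ over $\bbZ$. The geometric fibres of $\mathbf G$ are as in Subsection~\ref{subsec:dense}, and their degrees are bounded by B\'ezout's inequality.

\begin{lemma}\label{lem:reduce}
If a quotient of $F$ has a representation in $\GL_d(K)$ whose image is not virtually solvable, then it has a dense representation in $\mathbf G(\overline K)$ for some $\mathbf G\in\mathcal L_d$.
\end{lemma}
\begin{proof}
Let $H$ be the Zariski closure of the image. The quotient of $H^\circ$ by its radical is non-trivial, and its adjoint group is a product of simple groups which are permuted by $H$. Let $S$ be the product of the factors in one orbit. Every automorphism of the algebraic group $S$ is the product of an inner automorphism and a diagram automorphism. So conjugation defines a surjective morphism from $H$ to a group $S\rtimes A$ of the required form.
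\end{proof}

\begin{lemma}\label{lem:open}
For $\mathbf G\in\mathcal L_d$ there is an open subscheme $U\subseteq\mathbf G^k$ with the following properties. In characteristic zero, every geometric point of $U$ is dense. For almost all $p$, every dense point in characteristic $p$ lies in $U$.
\end{lemma}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $\mathbf G$, of rank $g$ over $\bbZ$, and put $q=J(g)!$. Define $U$ by three open conditions on $\rho$:
\begin{enumerate}[(a)]
\item $\rho(F)$ maps onto $A$;
\item $\Ad\rho(F)$ spans $\End(\mathfrak g)$;
\item $\Ad\rho([a^q,b^q])\neq1$ for some $a,b\in F$.
\end{enumerate}
Let $\rho$ be a point of $U$ in characteristic zero. By (b), the Lie algebra of the closure of $\rho(F)$ is $0$ or $\mathfrak g$. The first case is excluded by (c) and Jordan's theorem. So $\rho$ is dense by (a).

Conversely, a dense point in any characteristic satisfies (a), and it satisfies (c) by Theorem~\ref{thm:tits}. It satisfies (b) as soon as the adjoint image of the geometric fibre of $\mathbf G$ spans $\End(\mathfrak g)$. In characteristic zero this holds by Burnside's theorem, because $A$ is transitive on the simple ideals of $\mathfrak g$. Therefore it holds for almost all $p$.
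\end{proof}

\begin{proposition}\label{pr:nonsolvable}
Let $r\geq k$ and $d\geq1$. With overwhelming probability, every representation of $\Gamma$ of degree $d$, over any field, has virtually solvable image.
\end{proposition}
\begin{proof}
We may assume that $r=k$. By Lemma~\ref{lem:reduce}, it suffices to exclude dense representations for a fixed $\mathbf G\in\mathcal L_d$, of relative dimension $g$. Let $V_j\subseteq\mathbf G^k$ be defined by $w_1,\dots,w_j$. Let $e_j(p)$ be the value of $\edim$ on its geometric fibre in characteristic $p\geq0$. Thus $e_0(p)\leq kg$, and $e_j(p)$ does not increase with $j$.

Cover the scheme $U$ of Lemma~\ref{lem:open} by finitely many principal open sets $\{\varphi\neq0\}$. The set $V_j\cap\{\varphi\neq0\}$ becomes closed after adding a variable $T$ and the equation $T\varphi=1$. It is then defined by a bounded number of equations, of degree at most $C\ell$ and with coefficients of absolute value at most $e^{C\ell}$. So Lemmas~\ref{lem:primes} and~\ref{lem:open} give a set $\mathcal P_j$ of at most $\ell^C$ primes, depending only on $w_1,\dots,w_j$, such that
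\begin{equation}\label{eq:goodprimes}
e_j(p)\leq e_j(0)\quad\text{for all }p\notin\mathcal P_j\qquad(1\leq j\leq k).
\end{equation}

We now condition on $w_1,\dots,w_{i-1}$ and use Proposition~\ref{pr:cut}, \eqref{eq:degV} and a union bound. With overwhelming probability, for all $i$,
\begin{equation}\label{eq:drop}
e_i(p)\leq e_{i-1}(p)-g\quad\text{for all }p\in\{0\}\cup\mathcal P_1\cup\dots\cup\mathcal P_{i-1}.
\end{equation}
Assume that \eqref{eq:drop} holds. Then $e_j(0)\leq(k-j)g$ for all $j$. In particular $e_k(0)\leq0$, and by Lemma~\ref{lem:orbit} there is no dense representation in characteristic zero.

Let $p$ be a prime. If $p$ lies in no $\mathcal P_j$, then $e_k(p)\leq0$ by \eqref{eq:goodprimes}. Otherwise let $j$ be minimal with $p\in\mathcal P_j$. Then
\[
e_j(p)\leq e_{j-1}(p)\leq(k-j+1)g,
\]
and \eqref{eq:drop} for $i=j+1,\dots,k$ gives $e_k(p)\leq g$. In both cases, the last assertion of Lemma~\ref{lem:orbit} shows that $V_k$ has no essential component in characteristic $p$.
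\end{proof}

\section{Virtually solvable representations}\label{sec:solvable}

\subsection{Subgroups of bounded index}
Here the Haar measure suffices. Its use for random balanced presentations goes back to Dunfield and Thurston \cite{DT06}.

\begin{lemma}\label{lem:index}
Let $r\geq k$ and $N\geq1$. With high probability, every subgroup of $\Gamma$ of index at most $N$ has finite abelianisation.
\end{lemma}
\begin{proof}
After increasing $N$, it suffices to consider normal subgroups. There are finitely many possibilities for the preimage $R\unlhd F$ of such a subgroup. Fix one, and put $Q=F/R$ and $M=R^{\mathrm{ab}}\otimes\bbZ_2$.

The chain complex of the Cayley graph of $Q$ gives Gasch\"utz's isomorphism $M\otimes\bbQ\simeq\bbQ_2\oplus\bbQ_2[Q]^{k-1}$. So $M\otimes\bbQ$ can be generated by $r$ elements as a $\bbQ_2[Q]$-module. The tuples in $M^r$ which fail to generate it are defined by the vanishing of certain minors, not all of which are identically zero. By Lemma~\ref{lem:dichotomy} they form a null set. The preimage $X$ of this set in $\widehat R^{\,r}$ is a closed null subset of $\widehat F^{\,r}$.

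If the relators lie in $R$ and the image of $R$ in $\Gamma$ has infinite abelianisation, then $(w_1,\dots,w_r)\in X$. We conclude by Lemma~\ref{lem:transfer}(ii).
\end{proof}

\subsection{Representations with finite image}
Lemma~\ref{lem:index} does not exclude images such as $\bbZ[\zeta]\rtimes\langle\zeta\rangle\leq\GL_2(\bbC)$, where $\zeta$ is a root of unity of large order. For these we use a concentration estimate of Hal\'asz type \cite{Ha77} and the decoupling argument of Costello, Tao and Vu \cite{CTV06}.

Let $R\unlhd F$ have finite index $q$. An \emph{$R$-representation} is an irreducible complex representation $\sigma\colon F\to\GL(M)$ with finite image such that $\sigma(R)$ is abelian. Its restriction to $R$ is a sum of conjugate linear characters $\chi$, and we call their common order the \emph{level} of $\sigma$. Since $\sigma$ occurs in $\mathrm{Ind}_R^F\chi$, we have $\dim M\leq q$.

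\begin{lemma}\label{lem:rank}
Given $R$ and $\kappa>0$, there are $m_0$ and $\ell_0$ with the following property. Let $\sigma\colon F\to\GL(M)$ be an $R$-representation of level greater than $m_0$, and let $W\leq Z^1(F,M)$ be a subspace which contains no non-zero coboundary. For $\ell\geq\ell_0$, the linear map
\[
D_w\colon W\to M,\qquad\phi\mapsto\phi(w),
\]
has maximal rank with $\lambda_\ell$-probability at least $1-\ell^{-\kappa}$.
\end{lemma}
\begin{proof}
Since $\kappa$ is arbitrary, Lemma~\ref{lem:transfer}(i) allows us to replace $\lambda_\ell$ by $\mu_\ell$. We may assume that $E=\Hom(W,M)$ is non-zero. We have $D_{uv}=D_u+\sigma(u)D_v$. On $R'=[R,R]\leq\ker\sigma$, the map $z\mapsto D_z$ is additive, and $D_{uzu^{-1}}=\sigma(u)D_z$ for $u\in F$. Fix a basis $y_1,\dots,y_s$ of $R$ and an integer $h>2^{q+1}\kappa$.

\medskip
\emph{Step 1:} There are $m_0$ and a finite set $Z\subseteq R'$ containing $1$, both depending only on $R$ and $h$, with the following property. For every non-zero linear form $\xi$ on $E$, the numbers $\xi(D_z)$, $z\in Z$, span a $\bbQ$-vector space of dimension greater than $h$.

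The span of the $D_z$, $z\in R'$, is a submodule of $E\simeq W^*\otimes M$. If it were proper, then some non-zero $\phi\in W$ would vanish on $R'$, because $M$ is irreducible. But $H^1(R/R',M)=0$, since $M$ is a sum of non-trivial characters of $R$. Also, restriction from $H^1(F,M)$ to $H^1(R,M)$ is injective. So $\phi$ would be a coboundary, a contradiction.

The algebra spanned by $\sigma(R)$ has dimension at most $q$. Hence $E$ is already spanned by the $D_z$ with $z\in Z_0$, where $Z_0$ consists of the conjugates of the $[y_i,y_j]$ by words of length at most $q$ in the basis of $R$.

Let $m_1$ be a common multiple of the orders of the roots of unity of degree at most $qh$ over $\bbQ$, and put $m_0=m_1q^s$. Let
\[
Y=\{y_1^{n_1}\cdots y_s^{n_s}:0\leq n_i\leq q\}.
\]
For each character $\chi$ occurring in $M$, some $\chi(y_i)^{m_1}$ has order greater than $q$. So $\chi(y)^{m_1}=1$ for at most $|Y|/(q+1)$ elements $y\in Y$. There are at most $q$ such characters. Hence for some $y\in Y$ all eigenvalues $\zeta$ of $\sigma(y)$ have degree greater than $qh$. Put
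\[
Z=\{1\}\cup\{u^izu^{-i}:u\in Y,\ z\in Z_0,\ 0\leq i<qh+q\}.
\]

Given $\xi\neq0$, choose $z\in Z_0$ with $\xi(D_z)\neq0$. Then $b_i=\xi(\sigma(y)^iD_z)=\sum_\zeta a_\zeta\zeta^i$, where the $a_\zeta$ are not all zero. Suppose that $b_0,\dots,b_{qh+q-1}$ span a space of dimension at most $h$ over $\bbQ$. Then the vectors $(b_j,\dots,b_{j+q-1})$, $0\leq j\leq qh$, are dependent over $\bbQ$. This yields a non-zero $P\in\bbQ[T]$ of degree at most $qh$ such that $\sum_\zeta a_\zeta P(\zeta)\zeta^i=0$ for $0\leq i<q$. By Vandermonde's determinant, $P(\zeta)=0$ for some $\zeta$. This is a contradiction.

\medskip
\emph{Step 2:} Let $z_1,\dots,z_N$ be independent and uniform in $Z$, and let $\xi_1,\dots,\xi_N$ be non-zero linear forms on $E$. Then $\sum_j\xi_j(D_{z_j})$ takes any given value with probability at most $CN^{-h/2}$, where $C$ depends only on $|Z|$ and $h$.

Let $\psi_j$ be the characteristic function of $\xi_j(D_{z_j})$, defined on the compact dual of the discrete group $\bbC$. By Fourier inversion and H\"older's inequality, the probability is at most $\max_j\int|\psi_j|^N$. The values of $\xi_j(D_{z_j})$ include $0$ and rationally independent numbers $a_1,\dots,a_h$. Therefore
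\[
|\psi_j(\theta)|^2\leq1-|Z|^{-2}\sum_{i=1}^h\bigl(1-\operatorname{Re}\theta(a_i)\bigr).
\]
Under the Haar measure, the $\theta(a_i)$ are independent and uniform on the circle. So
\[
\int|\psi_j|^N\leq\Bigl(\int_0^1e^{-N(1-\cos2\pi\tau)/(2|Z|^2)}\,d\tau\Bigr)^h\leq CN^{-h/2}.
\]

\medskip
\emph{Step 3:} Conclusion.

The elements of $Z$ have even length. So for some even $b$ the support of $\mu_b$ contains $Z$, and $\mu_b$ is a mixture of the uniform measure on $Z$, with positive weight, and another probability measure. Cut $w$ into blocks of $b$ letters and a remainder. Call a block \emph{special} if it is drawn from the first part of the mixture. With overwhelming probability there are $N\geq c\ell$ special blocks.

Condition on the positions of the special blocks and on the rest of the word. Since $Z\subseteq\ker\sigma$, we have
\[
D_w=D_0+\sum_{j=1}^N\sigma(u_j)D_{z_j},
\]
where $D_0$ and the $u_j$ are fixed, and the $z_j$ are independent and uniform in $Z$.

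Let $m=\min\{\dim W,\dim M\}\leq q$, and let $P$ be an $m\times m$ minor, viewed as a form of degree $m$ on $E$. Split the sum into $m$ parts $A_1,\dots,A_m$, each with at least $\lfloor N/m\rfloor$ terms. Take independent copies $A_i^0,A_i^1$ of each $A_i$. Applying the Cauchy--Schwarz inequality $m$ times, we get
\[
\bbP\bigl(P(D_w)=0\bigr)^{2^m}\leq\bbP\Bigl(P\bigl(D_0+\textstyle\sum_iA_i^{\epsilon_i}\bigr)=0\text{ for all }\epsilon\in\{0,1\}^m\Bigr).
\]
The alternating sum of these $2^m$ values is $\widetilde P(A_1^0-A_1^1,\dots,A_m^0-A_m^1)$, where $\widetilde P\neq0$ is the polarisation of $P$.

We substitute the arguments into $\widetilde P$ one at a time. A non-zero multilinear form becomes zero only if the next argument lies in a certain proper subspace of $E$. By Step 2, this has probability at most $C\ell^{-h/2}$. Hence $\bbP(P(D_w)=0)\leq C\ell^{-h/2^{q+1}}$, which suffices by the choice of $h$.
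\end{proof}

\begin{proposition}\label{pr:H1}
Let $r\geq k$ and $d\geq1$. With high probability, $H^1(\Gamma,M)=0$ for every complex representation $\sigma\colon\Gamma\to\GL(M)$ with finite image and $\dim M\leq d$.
\end{proposition}
\begin{proof}
We may assume that $\sigma$ is irreducible. By Jordan's theorem, $\sigma$ is an $R$-representation for some $R\unlhd F$ of index at most $J(d)$ which contains the relators. There are finitely many candidates for $R$, so we fix one, of rank $s$. Take $m_0$ from Lemma~\ref{lem:rank}, with $\kappa=s(s+1)+1$.

If the level of $\sigma$ is at most $m_0$, then $\ker\sigma$ has index at most $J(d)m_0^d$ in $\Gamma$. By Lemma~\ref{lem:index}, we may assume that all such subgroups have finite abelianisation. Then $H^1(\Gamma,M)$ embeds in $\Hom(\ker\sigma,M)=0$.

We may also assume that the image of $R$ in $\Gamma$ has finite abelianisation. By the Reidemeister--Schreier method, this abelianisation is the quotient of $\bbZ^s$ by vectors of $\ell^1$-norm at most $\ell$. So its order, and hence the level of $\sigma$, is at most $\ell^s$. Up to isomorphism, $F$ has at most $J(d)\ell^{s(s+1)}$ $R$-representations of level at most $\ell^s$.

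Fix one of them, of level greater than $m_0$. Let $W_0$ be a complement to the coboundaries in $Z^1(F,M)$, so that $\dim W_0\leq k\dim M$. Put $W_j=\{\phi\in W_{j-1}:\phi(w_j)=0\}$. By Lemma~\ref{lem:rank}, $W_k=0$ with probability at least $1-k\ell^{-\kappa}$. If $W_k=0$ and $\sigma$ factors through $\Gamma$, then every cocycle which vanishes on the relators is a coboundary, and $H^1(\Gamma,M)=0$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
With high probability, $\Gamma$ satisfies the conclusions of Proposition~\ref{pr:nonsolvable} in degree $d$, of Lemma~\ref{lem:index} with $N=d$, and of Proposition~\ref{pr:H1} in degree $d^2$. Suppose that such a group has a representation $\rho\colon\Gamma\to\GL_d(K)$ with infinite image. We may assume that $K$ is algebraically closed. Let $H$ be the Zariski closure of $\rho(\Gamma)$. Then $H^\circ$ is solvable and non-trivial.

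Suppose first that $H^\circ$ is not unipotent. After replacing $\rho$ by its semisimplification, $H^\circ$ is a non-trivial torus. The group $H$ permutes its weight spaces. The stabiliser $H_1$ of a weight space with non-trivial weight has index at most $d$. The determinant on this space is a character of $H_1$ which is non-trivial on $H^\circ$. So $\rho^{-1}(H_1)$ has infinite abelianisation, contrary to Lemma~\ref{lem:index}.

Suppose now that $H^\circ$ is unipotent, and put $\Gamma_0=\rho^{-1}(H^\circ)$. Finitely generated unipotent groups in positive characteristic are finite, so $K$ has characteristic zero. Then $M=H^\circ/[H^\circ,H^\circ]$ is a non-zero vector space of dimension at most $d^2$, on which $\Gamma$ acts through the finite group $\Gamma/\Gamma_0$. The natural homomorphism $\Gamma_0\to M$ is equivariant and non-zero. Therefore
\[
H^1(\Gamma,M)\simeq\Hom(\Gamma_0,M)^{\Gamma/\Gamma_0}\neq0 .
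\]
The representation $M$ is defined over $\overline{\bbQ}$, so we obtain a complex representation with the same property. This contradicts Proposition~\ref{pr:H1}.
\end{proof}

Our method bounds the dimension of the essential components, but it does not determine their number. We therefore leave open the following part of the picture described in \cite{BBV}.

\begin{prob}\label{prob:irr}
Let $G$ be a connected, simply connected complex semisimple group. Can one prove without GRH that, with high probability, $\Hom(\Gamma,G)$ has exactly one essential component when $r\leq k-2$, and at least one when $r=k-1$?
\end{prob}

\end{document}
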